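\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\setlist{topsep=1ex,itemsep=0ex}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{theorem_main}{Main Theorem}
\newtheorem*{result_main}{Main Result}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\poly}{\mathrm{poly}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\Rand}{\mathrm{Rand}}
\newcommand{\Det}{\mathrm{Det}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ft}{\textsc{Far-Tips}}
\newcommand{\wm}{\textsc{Welfare-Maximization}}

\title{Couples Gain More Than Crowds:\\The Cost of Beating $1/2$ in Subadditive Combinatorial Auctions}
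\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\setlength{\parskip}{8pt}\setlength{\parindent}{0pt}
How much must $n$ subadditive bidders communicate to obtain a $(\frac12+\eps)$ fraction of the optimal welfare from $m$ items? Ezra, Feldman, Neyman, Talgam-Cohen and Weinberg showed that two bidders need $\Omega(e^{\sqrt m})$ bits when $\eps=6/\log_2 m$. \emph{We answer the question for every fixed $n$ and every $\eps$, up to a logarithmic factor in the exponent.}

Let $\lambda=2^{-1/(2\eps)}$ if $n=2$, and $\lambda=\eps^{2\log n/\log(n-1)}$ if $n\ge3$. We give a deterministic protocol with communication $\poly(m)\exp(O(m\lambda))$, and prove that randomized protocols need $\poly(\eps)\exp(\Omega(m\lambda/\log(1/\lambda)))$.

Consequently, the best ratio for two bidders with polynomial communication is $\frac12+\frac{1+o(1)}{2\log_2 m}$. A third bidder changes the order of the second term, and the best ratio drops to $\frac12+\widetilde\Theta(m^{-0.315\ldots})$. The proofs use a new family of subadditive valuations and a refinement of Feige's rounding scheme that matches it.
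\end{abstract}

\section{Introduction}

\paragraph{Background.} In a combinatorial auction, a set $M$ of $m$ items is divided among $n$ bidders. Only bidder $i$ knows her valuation $v_i$, and the goal is an allocation $(S_1,\dots,S_n)$ with large welfare $\sum_i v_i(S_i)$. A valuation has exponentially many entries, so communication is an obstacle even for cooperative bidders with unlimited computing power~\cite{NS06}. We consider monotone valuations that are \emph{subadditive}, meaning that $v(S\cup T)\le v(S)+v(T)$ for all $S,T$.

\paragraph{State of the art.} Feige~\cite{Fei09} obtained a $\frac12$-approximation with polynomial communication for every $n$. Dobzinski, Nisan and Schapira~\cite{DNS10} showed that beating $\frac12+\frac1{2n}$ takes exponential communication. Ezra et al.~\cite{EFN19} proved that $\frac12$ is the right constant already for $n=2$. Their main theorem says that a randomized $(\frac12+\frac6{\log m})$-approximation needs $\Omega(e^{\sqrt m})$ bits, and they gave a polynomial protocol with ratio $\frac12+\Omega(\frac1{\log m})$. (Logarithms are in base $2$.)

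\paragraph{Beyond $\frac12$.} Call $\eps$ the \emph{advantage} of a $(\frac12+\eps)$-approximation. For two bidders, these results locate the best advantage up to a constant factor. That factor matters, because $1/\eps$ turns out to appear two exponentials deep in the communication cost. For any fixed $n\ge3$, the best upper bound on the advantage that we know of is the two-bidder bound $O(1/\log m)$, and we know of no earlier protocol with a positive advantage. We settle both cases.

\begin{result_main}[Informal]
With polynomial communication, the best advantage for two subadditive bidders is $(1+o(1))/(2\log m)$. For each fixed $n\ge3$ it is $m^{-1/\beta_n}$ up to logarithmic factors, where $\beta_n=2\log n/\log(n-1)$.
\end{result_main}

\paragraph{Implications.} Our bounds cover all communication budgets. Here are three consequences, each valid for both deterministic and randomized protocols.

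(1) For two bidders, polynomial communication achieves advantage $1/(2\log m-2\log\log m)$, but not $1/(2\log m-5\log\log m)$.

(2) With $2^t$ bits, where $t=\omega(\log m)$ and $t=o(m)$, the best two-bidder advantage is $(1+o(1))/(2\log(m/t))$. In particular, the $e^{\sqrt m}$ bound of~\cite{EFN19} holds already at advantage $(1+o(1))/\log m$. At their advantage $6/\log m$, it rises to $\exp(\Omega(m^{11/12}/\log m))$.

(3) For three bidders, advantage $m^{-0.32}$ takes polynomial communication, while advantage $m^{-0.31}$ takes $\exp(m^{\Omega(1)})$.

\subsection{Main Result and Intuition}

\begin{theorem_main}
Fix $n\ge2$. For $0<\eps\le\frac12$, let
\[
\lambda=\begin{cases}2^{-1/(2\eps)}&\text{if }n=2,\\ \eps^{\beta_n}&\text{if }n\ge3.\end{cases}
\]
Every randomized $(\frac12+\eps)$-approximation for $n$ monotone subadditive bidders needs communication
\[
\Omega(\eps^4)\cdot\exp\Big(\Omega\Big(\frac{m\lambda}{\log(1/\lambda)}\Big)\Big).
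\]
There is a deterministic one with communication $\poly(m)\cdot\exp(O(m\lambda))$. All implicit constants depend only on $n$.
\end{theorem_main}

The lower bound is Theorem~\ref{thm:lower}, and the protocols are Theorems~\ref{thm:two} and~\ref{thm:many}.

As in~\cite{EFN19}, the lower bound starts from a valuation that has many valuable sets, yet yields low welfare when all bidders share it. If a set $A$ has value $1$, the sets disjoint from $A$ must have low value to keep the welfare down. Subadditivity then forces the intersection of two valuable sets to have high value, and so on. With two bidders the effect shrinks by a fixed amount at each step. With $n\ge3$ bidders the penalty is shared among $n-1$ of them, so the effect shrinks geometrically. After $r$ steps it is about $(n-1)^{-r}$. We can afford $r$ steps as long as any $2r$ valuable sets intersect, and such an intersection has about $mn^{-2r}$ items. This is the origin of $\beta_n$.

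To handle randomized protocols we need to move gradually from one such valuation to another. Ezra et al.\ do so by moving items, at the cost of a constant factor in the advantage. We take averages of valuations instead, which costs almost nothing. For two bidders, the communication problem that results is the known Gap-$\ell_\infty$ problem~\cite{SS02,BJKS04}.

The protocols follow the same chain of intersections. For two bidders, one telescoping sum suffices. For more bidders we start from Feige's rounding, which reads an allocation off each vertex of a graph and gives every bidder half of her value. We plant \emph{sources} in this graph, at which one bidder gets her full value. This is consistent as long as no item connects two sources. The main work is to build a graph in which a $\Theta((n-1)^{-r})$ fraction of the vertices are sources, and each vertex leaves only $O(1+mn^{-2r})$ items to be settled by exhaustive search.

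\subsection{Extensions}

Our lower bound is explicit in $n$, and so applies when $n$ grows with $m$. With just $\lceil\log m\rceil$ bidders, advantage $(\log m)^3/\sqrt m$ needs superpolynomial communication. The bound of~\cite{DNS10} reaches this scale only with about $\sqrt m$ bidders. In the other direction, Proposition~\ref{prop:warmup} gives advantage $1/(60mn)$ with $\poly(m,n)$ communication for every $n$. So for all $3\le n\le\poly(m)$ the best advantage is $m^{-\Theta(1)}$, although we identify the exponent only for fixed $n$.

\subsection{Related Work}

\paragraph{Subadditive bidders.} The table lists bounds on the advantage of randomized protocols with polynomial communication.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{||c||c|c||}
\hline
 & $n=2$ & Fixed $n\ge3$\\ \hline
Earlier hardness & $6/\log m$~\cite{EFN19} & $6/\log m$~\cite{EFN19}\\ \hline
Earlier protocol & $\Omega(1/\log m)$~\cite{EFN19} & $0$~\cite{Fei09}\\ \hline
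This paper (both directions) & $(1+o(1))/(2\log m)$ & $\widetilde\Theta(m^{-1/\beta_n})$\\ \hline
\end{tabular}
\end{center}

For two bidders and \emph{deterministic} protocols, our lower bound already follows from the \textsc{Equality} reduction in~\cite[Section 4]{EFN19}. The new parts for $n=2$ are the randomized bound and the matching protocol. Qiu, Weinberg and Zhang~\cite{QWZ25} prove an $n$-bidder hardness result that survives restriction to subsets of the bidders, with lower-order term $O(\log n/\log m)$. Ron, Thomas, Weinberg and Zhang~\cite{RTWZ24} separate truthful from non-truthful protocols for three bidders who are subadditive or single-minded. We do not consider incentives.

\paragraph{Techniques.} Our basic two-bidder valuation is that of~\cite{EFN19}, which builds on set-cover valuations from~\cite{Fei09,BR11}. The case $r=1$ of our valuation for $n\ge3$ is essentially that of~\cite{DNS10}. The communication bound uses the direct-sum method of Bar-Yossef et al.~\cite{BJKS04}, with an AM--GM step in the spirit of Jayram~\cite{Jay09}. Repeatedly intersecting sets from a fractional solution is the idea behind the protocol of~\cite{EFN19}. Rounding by orienting an edge-colored graph of high girth is due to Feige~\cite{Fei09}.

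\subsection{Summary}

We determine the trade-off between communication and advantage for every fixed number of subadditive bidders. Two questions remain. The first is the exponent of the advantage when $n$ grows. The second is the factor $\log(1/\lambda)$ in the Main Theorem. For $n=2$ it reflects the gap between the bounds $\exp(\Omega(m/(L2^L)))$ and $\exp(O(m/2^L))$ of Kleitman and Spencer~\cite{KS73} on the size of $L$-independent families, which to our knowledge is still open. By Proposition~\ref{prop:reduction}, larger families would improve our lower bound, and a protocol with an asymptotically smaller exponent would improve their upper bound.

\section{Preliminaries}\label{sec:prelim}

We assume $m\ge2$ and write $\overline S=M\setminus S$. A \emph{valuation} is a monotone subadditive function $v:2^M\to\mathbb R_{\ge0}$ with $v(\emptyset)=0$. Up to a common scaling, values are integers of $\poly(m)$ bits. An \emph{allocation} is a tuple of $n$ disjoint sets, and $\opt$ is the largest welfare of an allocation. Bidders write their messages on a shared blackboard, and local computation is free.

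\begin{definition}[\wm$(n,m,\alpha)$]
Each bidder holds a valuation, and a target $C>0$ is public. The output must be $1$ if $\opt\ge C$, and $0$ if $\opt<\alpha C$.
\end{definition}

Let $\Rand_n(m,\eps)$ be the public-coin complexity of this problem for $\alpha=\frac12+\eps$, with error $\frac13$. Let $\Det_n(m,\eps)$ be the deterministic complexity of \emph{finding} an allocation of welfare at least $(\frac12+\eps)\opt$. A search protocol solves the decision problem once the bidders announce their values for its output. So we bound $\Rand_n$ from below and $\Det_n$ from above.\footnote{Guarantees in expectation are also covered. A protocol with expected welfare $(\frac12+\eps)\opt$ reaches $(\frac12+\eps-\eps^2)\opt$ with probability at least $\eps^2$, so $O(\eps^{-2})$ runs solve the decision problem for $\eps-\eps^2$. This changes $\lambda$ by a constant factor, and the lower bound by a factor $\poly(\eps)$ and an additive $\poly(m)$.}

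A \emph{fractional allocation} consists of distributions $D_1,\dots,D_n$ over subsets of $M$ such that $\sum_i\Pr_{A\sim D_i}[j\in A]\le1$ for each item $j$. The configuration LP can be solved with polynomially many demand queries, which gives the following.

\begin{fact}[\cite{NS06,BN07}]\label{fact:LP}
For any monotone set functions $u_1,\dots,u_n$ with $\poly(m)$-bit values, a deterministic protocol with $\poly(m,n)$ communication makes public a fractional allocation with rational probabilities that maximizes $\sum_i\EE_{A\sim D_i}[u_i(A)]$.
\end{fact}

Call $a=(a_1,\dots,a_n)$ \emph{achievable} if some allocation $O$ has $v_i(O_i)\ge a_i$ for all $i$. A \emph{packing} for $a$ is a fractional allocation in which each $D_i$ is supported on sets with $v_i(A)\ge a_i$. Every achievable vector has a packing. Fact~\ref{fact:LP}, applied to the indicators of $v_i(A)\ge a_i$, finds a packing whenever one exists.

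\paragraph{Guessing with accuracy $\eta$.} The bidders announce $v^*=\max_i v_i(M)\le\opt$. There are at most $(n/\eta+1)^n$ vectors whose entries are multiples of $\eta v^*/n$ in $[0,v^*]$. One of them is achievable and satisfies $\sum_i a_i\ge(1-\eta)\opt$. Our protocols for fixed $n$ try all these vectors, skip those without a packing, and return the best allocation found. This costs a factor $\poly(1/\eta)$, and lets us assume that an achievable $a$ and a packing for it are public.

\section{Main Construction}\label{sec:construction}

We first build one valuation from a collection of sets, and then interpolate between such valuations. Some proofs are in Appendix~\ref{app}.

\begin{definition}
A collection $\cA$ of subsets of $M$ is \emph{$L$-intersecting} if any $L$ of its members, not necessarily distinct, share an item. Let $\tau_\cA(S)$ be the least number of members of $\cA$ whose intersection is contained in $S$, or $\infty$ if there are none. The empty intersection is $M$.
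\end{definition}

Fix an $L$-intersecting $\cA$ and write $\tau=\tau_\cA$. Then $\tau$ is nonincreasing, it vanishes only at $M$, and
\begin{equation}\label{eq:tau}
\tau(S\cap T)\le\tau(S)+\tau(T),\qquad \tau(\emptyset)\ge L+1.
\end{equation}
We define
\[
f_\cA(S)=\gamma+z(\tau(S))-y(\tau(\overline S)),
\]
where the constant $\gamma$, the nonincreasing functions $y,z:\{0,1,\dots,\infty\}\to[0,1]$, and an associated parameter $\delta$ are as follows.
\begin{enumerate}[label=(\alph*)]
\item For $n=2$ and any $L\ge1$, let $\gamma=\frac{L+1}{2L}$, let $y(d)=z(d)=\max\{\gamma-d/L,0\}$, and let $\delta=\frac1{2L}$.
\item For $n\ge3$ and $L=2r$ with $r\ge1$, let $\gamma=\frac12$ and $\delta=\frac1{2n}(n-1)^{1-r}$. Let $y(d)=\frac12(n-1)^{-d}$ for $d<r$, and $y(d)=0$ for $d\ge r$. Let $z(0)=\frac12$, and $z(d)=y(d-1)$ for $d\ge1$.
\end{enumerate}

\begin{lemma}\label{lem:subadd}
The function $f_\cA$ is a valuation.
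\end{lemma}

\begin{lemma}\label{lem:welfare}
Every $A\in\cA$ has $f_\cA(A)\ge1$. Every allocation has $\sum_i f_\cA(S_i)\le n(\frac12+\delta)$.
\end{lemma}

\begin{proof}
If $A\in\cA$, then $\tau(A)\le1$, and hence $\tau(\overline A)\ge L$. The first claim follows from $\gamma+z(1)=1$ and $y(L)=0$.

For $n=2$, the second claim follows from monotonicity and $f_\cA(S)+f_\cA(\overline S)=2\gamma=1+2\delta$. Let $n\ge3$. If $\tau(S_i)>r$ for all $i$, every bidder has value at most $\frac12$. Otherwise, say that $d=\tau(S_1)\le r$. For $i\ne1$, we have $\tau(S_i)>r$ by~\eqref{eq:tau}, and $\tau(\overline{S_i})\le d$ because $\overline{S_i}\supseteq S_1$. So the welfare is at most
\[
\frac n2+z(d)-(n-1)y(d).
\]
The term $z(d)-(n-1)y(d)$ is nonpositive for $d<r$, and equals $n\delta$ for $d=r$.
\end{proof}

The valuable sets will come from the following $n$-part version of the independent families of~\cite{KS73}.

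\begin{definition}
Partitions $(S_{\kappa,1},\dots,S_{\kappa,n})$ of $M$, indexed by $\kappa\in[k]$, are \emph{$L$-independent} if every collection with at most one part from each partition is $L$-intersecting.
\end{definition}

\begin{lemma}\label{lem:indep}
There exist $k=\lfloor\frac1n\exp(m/(Ln^L))\rfloor$ partitions that are $L$-independent.
\end{lemma}

Fix $k$ such partitions. Let $\Gamma$ be the tree formed by $n$ paths, called \emph{legs}, that have $R$ edges each and share one endpoint, the \emph{center}. The other endpoint of leg $l$ is \emph{tip} $l$. Call $x,x'\in\Gamma^k$ \emph{close} if in every coordinate they are equal or adjacent vertices. For $x\in\Gamma^k$ and $\theta\in[R]$, define
\[
\cA_\theta(x)=\{S_{\kappa,l}: x_\kappa\text{ is on leg $l$, at distance at least $\theta$ from the center}\},
\qquad
v_x=\frac1R\sum_{\theta=1}^R f_{\cA_\theta(x)}.
\]

\begin{lemma}\label{lem:interp}
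For every $x\in\Gamma^k$:
\begin{enumerate}[label=(\arabic*)]
\item $v_x$ is a valuation, and $\sum_i v_x(S_i)\le n(\frac12+\delta)$ for every allocation.
\item If $x_\kappa$ is tip $l$, then $v_x(S_{\kappa,l})\ge1$.
\item If $x'$ is close to $x$, then $|v_x(S)-v_{x'}(S)|\le2/R$ for all $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $\cA_\theta(x)$ is $L$-intersecting, so (1) and (2) follow by averaging Lemmas~\ref{lem:subadd} and~\ref{lem:welfare}. For (3), note that $z(\tau_\cA(S))$ lies in $[0,1]$ and can only grow when $\cA$ grows. Since $\cA_{\theta+1}(x)\subseteq\cA_\theta(x')$ for $1\le\theta<R$,
\[
\sum_\theta z\big(\tau_{\cA_\theta(x)}(S)\big)\le1+\sum_\theta z\big(\tau_{\cA_\theta(x')}(S)\big).
\]
The same holds with $x$ and $x'$ exchanged, and for the terms involving $y$.
\end{proof}

\section{Hardness for Randomized Protocols}\label{sec:lower}

In this section $n$ need not be fixed.

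\begin{theorem}\label{thm:lower}
For all $m$, all $0<\eps\le\frac12$ and all $n\ge3$,
\[
\Rand_2(m,\eps)\ge\frac{\eps^4}{20000}\exp\Big(\frac{\eps m\,2^{-1/(2\eps)}}{6}\Big),
\qquad
\Rand_n(m,\eps)\ge\frac{\eps^2}{2500n^5}\exp\Big(\frac{m\eps^{\beta_n}}{4n^2\log(1/\eps)}\Big).
\]
\end{theorem}

\subsection{The \ft\ Problem}

\begin{definition}[\ft$(n,k,R)$] This is a promise problem for $n$ players.
\begin{itemize}
\item \textbf{Input:} Player $i$ holds $x^i\in\Gamma^k$.
\item \textbf{Output:} $0$ if the inputs are pairwise close, and $1$ if in some coordinate the players hold $n$ distinct tips.
\end{itemize}
\end{definition}

For $n=2$ the tree is a path, and this is Gap-$\ell_\infty$. We adapt the argument of~\cite{BJKS04} to $n$ players.

\begin{proposition}\label{prop:ft}
A public-coin protocol for \ft$(n,k,R)$ with error $\frac13$ uses at least $k/(18n^4R^2)$ bits.
\end{proposition}

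\begin{proof}
Suppose the protocol uses $c$ bits. Let $\Pi$ be its transcript, including the public coins and the output. For each coordinate $\kappa$ independently, draw a uniform bit $B_\kappa$ and a uniform pair $J_\kappa=(uw,i)$. Here $uw$ is an edge of $\Gamma$ with $u$ nearer the center, and $i$ is a player, so there are $n^2R$ such pairs. In coordinate $\kappa$, players before $i$ get $w$ and players after $i$ get $u$. Player $i$ gets $w$ if $B_\kappa=1$, and $u$ otherwise.

The bits are independent given $J$, so $\sum_\kappa I(\Pi;B_\kappa\mid J)\le I(\Pi;B\mid J)\le c$. Fix $\kappa$ with $I(\Pi;B_\kappa\mid J)\le c/k$. For $a\in\Gamma^n$, let $P_a$ be the law of $\omega=(J_{-\kappa},\Pi)$ when coordinate $\kappa$ is set to $a$ and the others are drawn as above. Given $J_{-\kappa}$, each remaining bit affects the input of just one player. The rectangle property of protocols therefore gives nonnegative functions $q_i$ with
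\begin{equation}\label{eq:rect}
P_a(\omega)=\prod_{i=1}^n q_i(\omega,a_i).
\end{equation}

Each value of $J_\kappa$ specifies two tuples $a,a'$, one for each value of $B_\kappa$. Given this value of $J_\kappa$, Pinsker's inequality shows that the mutual information between $\omega$ and $B_\kappa$ is at least $\frac12\TV(P_a,P_{a'})^2$, where $\TV$ is total variation distance. The average of these informations is $I(\Pi;B_\kappa\mid J)$. By Cauchy--Schwarz, the $n^2R$ distances add up to at most
\[
\Delta=n^2R\sqrt{2c/k}.
\]
Write $P_0$ for the law when all players hold the center, and $P_l$ for the law when all hold tip $l$. The pairs $a,a'$ belonging to leg $l$ lead from the first of these tuples to the second, one step at a time. Hence $\sum_l\TV(P_0,P_l)\le\Delta$.

Now let $a^1,\dots,a^n$ be the cyclic shifts of $(\text{tip }1,\dots,\text{tip }n)$. By~\eqref{eq:rect}, $\prod_sP_{a^s}(\omega)=\prod_lP_l(\omega)$. The AM--GM inequality gives
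\[
\frac1n\sum_sP_{a^s}(\omega)\ \ge\ \min_lP_l(\omega)\ \ge\ P_0(\omega)-\sum_l\max\{P_0(\omega)-P_l(\omega),0\}.
\]
Sum this over all $\omega$ with output $0$. The correct output is $1$ under every $P_{a^s}$ and is $0$ under $P_0$. So $\frac13\ge\frac23-\Delta$, which is the claim.
\end{proof}

\subsection{Back to Welfare}

\begin{proposition}\label{prop:reduction}
Suppose there are $k$ partitions that are $L$-independent, and let $\delta$ be as in Section~\ref{sec:construction}. If $\eta>0$ and $\delta+\eta\le\eps\le\frac12$, then $\Rand_n(m,\eps)\ge k\eta^2/(288n^4)$.
\end{proposition}

\begin{proof}
Let $R=\lceil3/\eta\rceil\le4/\eta$. Given an instance of \ft, bidder $i$ takes the valuation $v_{x^i}$. If the answer is $1$, then Lemma~\ref{lem:interp}(2) shows that one of the partitions gives $\opt\ge n$. If the answer is $0$, all valuations are within $2/R$ of $v_{x^1}$, so $\opt\le n(\frac12+\delta+\frac2R)<n(\frac12+\eps)$. Apply Proposition~\ref{prop:ft}.
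\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For $n=2$, take $L=\lceil\frac1{2\eps}\rceil+1$ and $\eta=\eps^2$. Then $\delta\le\eps/(1+2\eps)\le\eps-\eta$, while $L\le\frac3{2\eps}$ and $2^L\le4\cdot2^{1/(2\eps)}$.

For $n\ge3$, let $r$ be the least integer with $(n-1)^r\ge1/\eps$, and take $L=2r$ and $\eta=\eps/2$. Then $\delta\le\eps/2$. Since $(n-1)^{r-1}<1/\eps$, we also have $n^L\le n^2\eps^{-\beta_n}$ and $L\le4\log(1/\eps)$.

Take $k$ from Lemma~\ref{lem:indep}. If $k=0$, the claimed bound is less than one bit. Otherwise $k\ge\frac1{2n}\exp(m/(Ln^L))$, and Proposition~\ref{prop:reduction} gives the bound. In this case $n$ and $1/\eps$ are $O(m)$, so the values used have $O(\log m)$ bits after scaling.
\end{proof}

\section{A Protocol for Two Bidders}\label{sec:two}

\begin{theorem}\label{thm:two}
For $0<\eps\le\frac12$, we have $\Det_2(m,\eps)\le\poly(m)\cdot2^{64m\lambda}$, where $\lambda=2^{-1/(2\eps)}$.
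\end{theorem}

Let $(a_1,a_2)$ be achievable, with a public packing $(D_1,D_2)$. Name the bidders so that $a_2\ge a_1$. The protocol has an integer parameter $k\ge0$.
\begin{enumerate}
\item Let $F_0=M$. For $h=1,\dots,k$, choose $A_h$ in the support of $D_1$ and $B_h$ in the support of $D_2$ so that $F_h=F_{h-1}\cap A_h\cap B_h$ has size at most $|F_{h-1}|/4$. Put $Y_h=F_{h-1}\cap A_h$.
\item Evaluate the allocations $(\overline{F_h},F_h)$ for $0\le h\le k$, the allocations $(Y_h,\overline{Y_h})$ for $1\le h\le k$, and the allocations $(Y,\overline Y)$ for all $Y\subseteq F_k$. Return the best one.
\end{enumerate}
The choice in Step 1 is possible because independent draws from $D_1$ and $D_2$ both contain a given item with probability at most $\frac14$. The communication is $\poly(m,k)\cdot2^{m/4^k}$.

\begin{proposition}\label{prop:two}
The returned welfare $W$ is at least $\big(\frac12+\frac1{4(k+1)}\big)(a_1+a_2)$.
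\end{proposition}

\begin{proof}
Let $(A_{k+1},B_{k+1})$ be an allocation that achieves $(a_1,a_2)$, and define $Y_{k+1}$ and $F_{k+1}$ as in Step 1. Then $F_{k+1}=\emptyset$. Also $Y_{k+1}\subseteq F_k$, so the protocol evaluates $(Y_{k+1},\overline{Y_{k+1}})$. For $1\le h\le k+1$, subadditivity and monotonicity give
\begin{align*}
a_1&\le v_1(Y_h)+v_1(\overline{F_{h-1}})\le v_1(Y_h)+W-v_2(F_{h-1}),\\
a_2&\le v_2(F_h)+v_2(\overline{Y_h})\le v_2(F_h)+W-v_1(Y_h).
\end{align*}
Adding these, $v_2(F_{h-1})-v_2(F_h)\le2W-a_1-a_2$. Summing over $h$ yields
\[
(k+1)(2W-a_1-a_2)\ge v_2(M)\ge a_2\ge\tfrac12(a_1+a_2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
We may assume $\eps\ge1/(2\log m)$, since the protocol for that value serves all smaller ones. If $\eps>\frac18$, then $64\lambda\ge1$, and the bidders can send their whole valuations. Otherwise take $k=\lfloor\frac1{4\eps}\rfloor-2$. Then $4^{-k}\le64\lambda$ and $\frac1{4(k+1)}\ge\frac\eps{1-4\eps}\ge\eps+\eps^2$. Guess with accuracy $\eps^2$ and apply Proposition~\ref{prop:two}.
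\end{proof}

\section{Protocols for Three or More Bidders}\label{sec:many}

\begin{theorem}\label{thm:many}
For fixed $n\ge3$ and $0<\eps\le\frac12$, we have $\Det_n(m,\eps)\le\poly(m)\cdot\exp(O(m\eps^{\beta_n}))$.
\end{theorem}

\subsection{Notation and Key Lemmas}

A \emph{template} $T=(S_1,\dots,S_n,F)$ is a tuple of disjoint sets of items, and its \emph{width} is $|F|$. For an allocation $O$, let $T(O)$ be the allocation that gives $S_i\cup(O_i\cap F)$ to bidder $i$. The bidders can search exhaustively over $F$, so in analyzing a template we may use an allocation $O$ that they do not know. The next lemma, proved in Appendix~\ref{app}, makes this precise.

\begin{lemma}\label{lem:select}
Let $\eta>0$, and let $T$ be drawn from a public distribution over templates of width at most $t$. A deterministic protocol with communication $\poly(m,n,1/\eta)\cdot2^t$ finds an allocation of welfare at least $\max_O\EE[\text{welfare of }T(O)]-\eta\,\opt$.
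\end{lemma}

We obtain templates from graphs. In a \emph{colored graph}, each edge has a color in $[n]$, and edges that meet at a vertex have different colors. For every $g$ there is a finite $n$-regular colored graph of girth at least $g$: take an $n$-regular graph of that girth~\cite{ES63}, pass to its bipartite double cover, and apply K\H{o}nig's edge-coloring theorem.

Edges will be labeled by sets of items. For a labeled graph $H$ and an item $j$, let $H_j$ be the spanning subgraph formed by the edges whose label contains $j$. Given a fractional allocation, \emph{random labels} are drawn independently, from $D_i$ on edges of color $i$. Put $\rho=(n-1)/n$.

\begin{lemma}\label{lem:paths}
Let $H$ be a colored graph with random labels. For each vertex $u$, item $j$ and $k\ge0$, the expected number of paths of length $k$ in $H_j$ that start at $u$ is at most $2\rho^k$. Over all lengths it is at most $2n$.
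\end{lemma}

\begin{proof}
Let $q_i=\sqrt{\Pr_{A\sim D_i}[j\in A]}$, so that $\|q\|_2\le1$. Let $B$ be the matrix with entries $q_iq_{i'}$ off the diagonal and zeros on it. A path from $u$ is determined by its sequence of colors, and consecutive colors differ. So for $k\ge1$ the expectation is at most $q^{\top}B^{k-1}q\le\|B\|^{k-1}$. As $B$ is symmetric and nonnegative, its norm is the maximum of $x^\top Bx$ over unit vectors $x$. Two applications of Cauchy--Schwarz give
\[
x^\top Bx=\Big(\sum_iq_ix_i\Big)^2-\sum_iq_i^2x_i^2\le\rho\Big(\sum_iq_ix_i\Big)^2\le\rho.
\]
Finally, $\rho^{k-1}\le2\rho^k$ and $\sum_{k\ge0}2\rho^k=2n$.
\end{proof}

\subsection{A First Protocol, for Any Number of Bidders}

Here is Feige's rounding. Suppose every $H_j$ is a forest, and orient each of its trees away from a root. At a vertex $u$, give item $j$ to bidder $i$ if the edge of color $i$ points into $u$ in $H_j$. This is an allocation, because in-degrees are at most one. The label of an edge of color $i$ is split between bidder $i$'s bundles at its two endpoints, so by subadditivity she gets half its value on average. The roots are arbitrary, and we can profit from choosing them.

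\begin{proposition}\label{prop:warmup}
For all $n\ge2$, we have $\Det_n\big(m,\frac1{60mn}\big)\le\poly(m,n)$.
\end{proposition}

\begin{proof}
Apply Fact~\ref{fact:LP} to $v_1,\dots,v_n$, and put random labels on an $n$-regular colored graph $H$ of girth at least $g$. Mark each edge independently with probability $p=1/(8mn)$. \emph{Promote} a marked edge if, for every $j$ in its label, it is the only marked edge in its component of $H_j$. Then discard every edge that lies on a cycle of some $H_j$. Each remaining tree has at most one promoted edge. If it has one, let that edge point into both its endpoints and orient the rest of the tree away from it. Otherwise use any root. In-degrees are still at most one.

Condition on the label $A$ of an edge $e$ of color $i$, and apply Lemma~\ref{lem:paths} to $H-e$ at both endpoints of $e$. If $e$ is marked, it fails to be promoted with probability at most $m\cdot4n\cdot p=\frac12$. It is discarded with probability at most $2mn\rho^{g-1}$, which is below $p/20$ for large $g$. If not discarded, it contributes at least $v_i(A)$ to the welfare at its endpoints, and twice that if promoted. So its expected contribution is at least $(1+0.4p)v_i(A)$. Each color has half as many edges as there are vertices. A random vertex therefore gives expected welfare at least $(\frac12+\frac p5)\opt$. Apply Lemma~\ref{lem:select} with $t=0$ and $\eta=p/20$.
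\end{proof}

\subsection{Networks}

To reach the optimal advantage we design the graph around the roots. From now on $n\ge3$ is fixed, and implicit constants depend only on $n$. Fix a vector $a$ and a packing for it, and name the bidders so that $a_1=\max_ia_i$. Fix integers $r,t\ge1$, and put $\mu=n^{-r}$.

\begin{definition}
A \emph{network} is a finite colored multigraph $H$ with the following data.
\begin{itemize}
\item Each vertex $u$ has a \emph{reserved set} $F_u\subseteq M$ of size at most $t$, empty unless stated otherwise.
\item Each edge $uw$ is \emph{ordinary} or \emph{wild}. An ordinary edge of color $i$ has $F_u=F_w=\emptyset$, and its label is in the support of $D_i$. A wild edge has label $M\setminus(F_u\cup F_w)$.
\item Some vertices are \emph{sources}. A source has no reserved items and no edge of color $1$.
\end{itemize}
A \emph{port} of color $i$ is a pair $(u,i)$ such that $u$ has no edge of color $i$, except that $(u,1)$ is not a port if $u$ is a source. The network is \emph{valid} if no component of any $H_j$ contains two sources.
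\end{definition}

Two ports are \emph{$j$-connected} if their vertices lie in the same component of $H_j$. A port is \emph{$j$-claimed} if that component contains a source. We track the following statistics of a network:
\begin{itemize}
\item $V$ and $s$, the numbers of vertices and sources;
\item $X=\sum_j\operatorname{cyc}(H_j)$, where $\operatorname{cyc}$ is the least number of edges whose removal leaves a forest;
\item $Q_j$, the number of ordered pairs of $j$-connected ports, with equal ports allowed;
\item $Y_j$, the number of $j$-claimed ports.
\end{itemize}
In particular, there are at most $Q_j$ ports.

\begin{lemma}\label{lem:network}
A valid network with $N$ ports defines a distribution over templates $T$ of width at most $t$ such that, for every allocation $O$ that achieves $a$,
\[
\EE[\text{welfare of }T(O)]\ge\frac12\sum_ia_i+a_1\cdot\frac{s-N-2X}{2V}.
\]
\end{lemma}

\begin{proof}
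Delete at most $X$ edges so that every $H_j$ is a forest. Root each tree at its source if it has one, and arbitrarily otherwise. Orient it away from the root. The template at a vertex $u$ has $F=F_u$, and its set $S_i$ consists of the items $j$ for which the edge of color $i$ points into $u$ in $H_j$. These sets are disjoint, since in-degrees are at most one and the labels at $u$ avoid $F_u$. At a source they are all empty, and there we set $S_1=M$ instead. Let $T$ be the template at a uniformly random vertex.

Consider a surviving edge $uw$ of color $i$, and bidder $i$'s bundles in the allocations $T(O)$ at $u$ and at $w$. Their union contains the label of $uw$. If the edge is wild, the union also contains $O_i\cap(F_u\cup F_w)$, and hence all of $O_i$. Either way, the two values add up to at least $a_i$. Each source contributes a further $v_1(M)\ge a_1$.

Let $N_i$ be the number of ports of color $i$. Before the deletions there were $(V-N_1-s)/2$ edges of color $1$, and $(V-N_i)/2$ edges of each color $i\ne1$. So the total welfare over all vertices is at least $\frac V2\sum_ia_i-\frac12a_1(N+s)-a_1X+a_1s$.
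\end{proof}

We thus want a valid network with many sources, few ports and few cycles. Its size is irrelevant, because building it takes no communication. This permits the following device.

\paragraph{Averaging.} All our statistics, and the number of ports of each color, are additive under disjoint union. Suppose a random network has finitely many outcomes, all valid and with rational probabilities. Take the disjoint union of the outcomes, with multiplicities proportional to their probabilities. This is a fixed valid network whose statistics are one common multiple of the expected statistics.

\medskip
We use two building blocks. For $b\ge1$, a \emph{$b$-tree of color $i$} is a rooted colored tree with all leaves at depth $b$. Its root has edges of all colors but $i$, and its other internal vertices have edges of all colors. The edges are ordinary, with random labels. It has $(n-1)^{b+1}$ ports at its leaves, and at most that many vertices. By Lemma~\ref{lem:paths}, for each item $j$,
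\begin{align}
\EE[\text{number of leaf ports in the root's component of $H_j$}]&\le2n\rho^b,\label{eq:root}\\
\EE[\text{number of ordered pairs of $j$-connected leaf ports}]&\le2n^2(n-1)^{b+1}.\label{eq:pairs}
\end{align}
The second block has ports that are rarely connected to one another.

\begin{lemma}\label{lem:filler}
For every $\xi>0$ there are an integer $P\ge1$ and a network $Z$ without sources or reserved items, such that:
\begin{enumerate}[label=(\arabic*)]
\item $Z$ has exactly $P$ ports of each color and $100n^3P$ vertices, and $X(Z)\le\xi P$.
\item For each $j$, there are at most $0.03P$ ordered pairs of distinct $j$-connected ports.
\end{enumerate}
\end{lemma}

\begin{proof}
Put random labels on an $n$-regular colored graph with $\nu$ vertices and girth at least $g$. Delete each edge independently with probability $\theta=1/(100n^3)$. In expectation there are $\theta\nu$ ports of each color.

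Fix $j$, and consider first the pairs of ports that arise from two different edges. There are $\nu n^2$ choices for the first vertex and the two colors. In expectation, there are at most $2n$ choices for the second vertex in the same component before the deletions. Both edges are deleted with probability $\theta^2$, independently of the labels. So these pairs contribute at most $2n^3\theta^2\nu=0.02\,\theta\nu$ in expectation.

The two ports arising from one edge can be $j$-connected only by a path of length at least $g-1$. Likewise, an edge lies on a cycle of $Z_j$ only if such a path joins its endpoints. So the expected number of the remaining pairs, and the expectation of $X$, are at most $2mn^2\rho^{g-1}\nu$. Take $g$ large, and average.
\end{proof}

\subsection{Closing the Ports}

Call a valid network with $s\ge1$ sources \emph{$N$-tame} if $Q_j\le Ns$ and $Y_j\le\mu Ns$ for every item $j$. The following proposition is the heart of the protocol.

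\begin{proposition}\label{prop:halve}
There is a constant $C$, depending only on $n$, for which the following holds when $t\ge Cm\mu^2$. Let $N>0$ be rational, let $H$ be $N$-tame, and let $\xi>0$. Then there is an $(N/2)$-tame network $H'$ with
\[
\frac{V(H')}{s(H')}\le\frac{V(H)}{s(H)}+CN,\qquad\frac{X(H')}{s(H')}\le\frac{X(H)}{s(H)}+\xi.
\]
\end{proposition}

\begin{proof}
Write $s=s(H)$, $W=Ns$ and $P=100n^2W$. We may replace $H$ by many disjoint copies of itself, and we may do the same with the network of Lemma~\ref{lem:filler}. So we may assume that $m\le\xi s$, and that there is a network $Z$ as in that lemma for this value of $P$, with $X(Z)\le\xi s/2$. We build a random network in four steps.

\medskip\noindent\textbf{Step 1: Cap and dilute.} Join each port of $H$, by a wild edge of its color, to a new vertex called a \emph{cap}. Each cap has $n-1$ ports. Add $Z$ disjointly, and let $U$ consist of two disjoint copies of the result. Then $U$ is valid, and all its claimed ports are at caps. For each $j$, it has at most $2(n^2W+0.03P)=0.08P$ ordered pairs of distinct $j$-connected ports. It has at most $2n(W+P)$ ports in all. Hence
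\begin{equation}\label{eq:U}
Q_j(U)\le4nP,\qquad Y_j(U)\le2n\mu W\le\mu P.
\end{equation}

\medskip\noindent\textbf{Step 2: Link.} For each color independently, choose a uniformly random bijection between the ports of that color in the two copies. Join matched ports by wild edges, called \emph{links}. Each copy has at least $P$ ports of each color, and $K!/(K-k)!\ge(K/e)^k$ for $0\le k\le K$. So any $k$ given disjoint pairs of ports are all linked with probability at most $(e/P)^k$.

A \emph{$j$-chain} from $x_1$ to $y_k$, where $k\ge1$, is a sequence $x_1,y_1,\dots,x_k,y_k$ of distinct ports of $U$ such that each $x_h$ is linked to $y_h$, and each $y_h$ with $h<k$ is $j$-connected to $x_{h+1}$ in $U$. With its endpoints fixed, such a sequence is specified by $k-1$ pairs of distinct $j$-connected ports. So for any ports $x$ and $y$,
\begin{equation}\label{eq:chain}
\Pr[\text{there is a $j$-chain from $x$ to $y$}]\le\sum_{k\ge1}(0.08P)^{k-1}(e/P)^k\le\frac4P.
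\end{equation}

The links increase $\operatorname{cyc}(U_j)$ by at most the number of cycles in the multigraph obtained by contracting each component of $U_j$. A cycle with $k$ links is specified by $k$ pairs of distinct $j$-connected ports. So the expected increase is at most $\sum_{k\ge1}(0.08e)^k\le1$.

\medskip\noindent\textbf{Step 3: Reserve or cut.} For a cap $w$, let $K_w$ be the set of items $j$ for which some $j$-chain leads from a $j$-claimed port at $w$ to a $j$-claimed port. Here ``claimed'' refers to $U$. If $|K_w|\le t$, set $F_w=K_w$. This is allowed because all edges at $w$ are wild, and it removes $K_w$ from their labels. If $|K_w|>t$, delete the links at $w$. Call the result $U'$.

We claim that $U'$ is valid. Suppose a path in $U'_j$ joins two sources. Since $U$ is valid, the path uses a link. Its links, taken in order, form a $j$-chain between $j$-claimed ports. The first of these ports is at a cap $w$, and so $j\in K_w$. But then the first link was deleted or lost $j$ from its label, a contradiction.

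By~\eqref{eq:U} and~\eqref{eq:chain}, we have $\EE\sum_w|K_w|\le\sum_j4Y_j(U)^2/P\le4m\mu^2P$. Each cap with $|K_w|>t$ reopens fewer than $2n$ ports. So the number $N'$ of ports of $U'$ satisfies
\[
\EE N'\le8n\cdot\frac{m\mu^2}t\cdot P.
\]
Every port of $U'$ is a port of $U$. A path in $U'_j$ either lies in $U_j$, or yields a $j$-chain between the components of $U_j$ that contain its ends. Therefore
\begin{align*}
\EE Q_j(U')&\le Q_j(U)+4Q_j(U)^2/P\le70n^2P,\\
\EE Y_j(U')&\le Y_j(U)+4Y_j(U)Q_j(U)/P\le17n\mu P.
\end{align*}

\medskip\noindent\textbf{Step 4: Extend.} Let $b$ be a constant, chosen below. Join each port $(u,i)$ of $U'$, by a wild edge of color $i$, to the root of an independent $b$-tree of color $i$. Call the result $H'$. Pendant trees change neither validity nor $X$. Ports in different new trees are $j$-connected only if each is in the component of its own root, and the two old ports were $j$-connected. So~\eqref{eq:root} and~\eqref{eq:pairs} give
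\begin{align*}
\EE Y_j(H')&\le2n\rho^b\cdot17n\mu P,\\
\EE Q_j(H')&\le(2n\rho^b)^2\cdot70n^2P+2n^2(n-1)^{b+1}\,\EE N'.
\end{align*}
Recall that $P=100n^2W$. Choose $b$, depending only on $n$, so that the first bound is at most $\mu W$ and the first term of the second is at most $W/2$. Then choose $C$ so large that $t\ge Cm\mu^2$ makes the last term at most $W/2$.

The network $H'$ has $2s$ sources, and $W=(N/2)\cdot2s$. So the conditions for being $(N/2)$-tame hold in expectation. Moreover,
\begin{align*}
\EE V(H')&\le2V(H)+2W+2V(Z)+(n-1)^{b+1}\,\EE N'=2V(H)+O(W),\\
\EE X(H')&\le2X(H)+2X(Z)+m\le2X(H)+2\xi s.
\end{align*}
Increase $C$ if necessary, and average.
\end{proof}

\subsection{Putting the Pieces Together}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Let $t=\lceil Cmn^{-2r}\rceil$. Start from an $r$-tree of color $1$ whose root is a source, and average. By~\eqref{eq:root} and~\eqref{eq:pairs}, the resulting network is $N_0$-tame for $N_0=2n^2(n-1)^{r+1}$, because $\mu N_0\ge2n\rho^r$. It has $X=0$ and $V/s\le N_0$.

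Apply Proposition~\ref{prop:halve} until the network is $\frac14$-tame, using values of $\xi$ that sum to at most $\frac18$. The final network has at most $s/4$ ports, and it satisfies $X\le s/8$ and $V/s\le(1+2C)N_0$. It depends only on public data. Since $a_1\ge\frac1n\sum_ia_i$, Lemma~\ref{lem:network} gives a public distribution over templates of width at most $t$ with
\[
\EE[\text{welfare of }T(O)]\ge\Big(\frac12+c(n-1)^{-r}\Big)\sum_ia_i
\]
whenever $O$ achieves $a$. Here $c\in(0,\frac12]$ depends only on $n$.

It remains to choose $r$. We may assume $\eps\ge1/m$, since the protocol for that value serves all smaller ones. If $3\eps>c/(n-1)$, then $m\eps^{\beta_n}=\Omega(m)$, and the bidders can send their whole valuations. Otherwise let $r\ge1$ be the largest integer with $c(n-1)^{-r}\ge3\eps$. Then
\[
n^{-2r}=\big((n-1)^{-r}\big)^{\beta_n}=O(\eps^{\beta_n}),
\]
so $t=O(1+m\eps^{\beta_n})$. Guess $a$ with accuracy $\eps$, and apply Lemma~\ref{lem:select} with $\eta=\eps$ to each guess. The communication is $\poly(m)\cdot2^t$, and the welfare is at least $\big((\frac12+3\eps)(1-\eps)-\eps\big)\opt\ge(\frac12+\eps)\opt$.
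\end{proof}

\appendix
\section{Missing Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:subadd}]
Write $f=f_\cA$. It is monotone because $\tau$, $y$ and $z$ are nonincreasing. Also $f(\emptyset)=0$, because $z(L+1)=0$ and $y(0)=\gamma$. It remains to prove that $f(S\cup T)\le f(S)+f(T)$ for nonempty $S$ and $T$.

\emph{Two bidders.} This case is essentially in~\cite{EFN19}, and we give a short proof. Put $\ell=L+1$ and $\sigma(S)=\tau(\overline S)$. By~\eqref{eq:tau}, the function $\sigma$ is monotone and subadditive, and $\sigma(S)+\sigma(\overline S)\ge\ell$. Separating the cases $\sigma(\overline S)<\ell/2$ and $\sigma(\overline S)\ge\ell/2$, we find
\[
Lf(S)=\max\big\{\min\{\sigma(S),\ell/2\},\ \ell-\sigma(\overline S)\big\}.
\]
If $f(S)$ and $f(T)$ are both at least $\gamma$, we are done, since $f\le2\gamma$. Otherwise say $f(T)<\gamma$, which forces $Lf(T)=\sigma(T)$. Adding $T$ to $S$ raises each term of the maximum by at most $\sigma(T)$, and the claim follows.

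\emph{Three or more bidders.} Let $d=\tau(S\cup T)$, $p=\tau(\overline S)$ and $q=\tau(\overline T)$. Then $p,q\ge1$, so $y(p),y(q)\le\frac14$. By~\eqref{eq:tau},
\[
\tau(T)\le d+p,\qquad\tau(S)\le d+q,\qquad d+p+q\ge2r+1.
\]
It therefore suffices to show that
\[
y(p)+y(q)+z(d)\le\tfrac12+z(d+p)+z(d+q).
\]
If $d\le1$, this holds because $z(d)=\frac12$, $z(d+p)\ge y(p)$ and $z(d+q)\ge y(q)$. If $d>r$, it holds because $z(d)=0$. Finally let $2\le d\le r$, so that $z(d)\le\frac14$. If $y(p)$ or $y(q)$ is zero, the left side is at most $\frac12$. Otherwise $p,q\le r-1$, and then $d+p+q\ge2r+1$ forces $p,q\ge2$. So $y(p),y(q)\le\frac18$, and again the left side is at most $\frac12$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:indep}]
In each partition, place each item in a uniformly random part, all independently. Consider a sequence of $L$ parts that never uses two different parts of one partition. Its intersection is empty with probability at most $(1-n^{-L})^m<\exp(-m/n^L)$. There are at most $(kn)^L\le\exp(m/n^L)$ such sequences, so with positive probability none has empty intersection.
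\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:select}]
Call a list of $K$ templates \emph{good for bidder $i$} if, for every $A\subseteq M$, the average of $v_i(S_i\cup(A\cap F))$ over the list is at least its expectation minus $\eta v_i(M)/n$. By Hoeffding's inequality, a list of independent samples fails to be good for $i$ with probability at most $2^m\exp(-2K\eta^2/n^2)$. This is at most $\frac1{4n}$ for some $K=\poly(m,n,1/\eta)$.

The bidders find a list that is good for everyone by the method of conditional expectations. Encode a list by $\ell=K(n+1)m$ bits, and fix these bits one at a time. For each value of the next bit that has positive conditional probability, every bidder announces the conditional probability that the list is not good for her, to within $1/(8n\ell)$. They take the value with the smallest announced sum. The true sum starts at no more than $\frac14$, and grows by at most $1/(4\ell)$ per step. At the end it is an integer less than $1$, so the list is good for all bidders.

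For each template in the list, bidder $i$ now announces $v_i(S_i\cup Y)$ for all $Y\subseteq F$. The bidders then know the best allocation of the form $T(O)$ with $T$ in the list. For any $O$, goodness with $A=O_i$ shows that its welfare is at least $\EE[\text{welfare of }T(O)]-\frac\eta n\sum_iv_i(M)$. Since $v_i(M)\le\opt$ for each $i$, the lemma follows.
\end{proof}

\end{document}
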